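\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\uni}{\mathfrak u}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\CC}{\mathbf C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\dlog}{d\log}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{Normality of classical nilpotent varieties in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over $\CC$, the nilpotent orbits with normal closure in types $B$, $C$, $D$
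were found by Kraft and Procesi \cite{KP}, apart from the very even orbits
$(a^{2r},b^2)$, which Sommers settled \cite{So}. In characteristic $p>2$,
Xiao and Shu \cite{XS}, building on Goldstein \cite{Go}, obtained a partial
classification. It leaves open the degenerations of type $d$ and the very
even orbits of the special orthogonal group.

We prove that the whole complex classification, including the theorem of
Sommers, holds in every odd characteristic. The proof rests on a result that
also covers the exceptional groups. In good characteristic, the normalization
of a nilpotent orbit closure is strongly $F$-regular and Gorenstein, has
rational singularities, and has the same graded character as over $\CC$. It
follows that Broer's vanishing theorem for $T^*(G/P)$ holds in good
characteristic, and that a closure which is not normal over $\CC$ is not
normal in any good characteristic.
\end{abstract}
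\maketitle

\section{Some lemmas in characteristic $p$}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $G$
be a simple, simply connected group over $k$ with Lie algebra $\g$. We assume
that $p$ is good and that $G$ is not of type $A$. Thus $p$ is odd and the rank
is at least two. (In type $A$ all nilpotent orbit closures are normal with
rational singularities \cite{Do}, \cite{MK}.) Fix opposite Borel subgroups
$B=TU$ and $TU^-$, with $U$ belonging to the positive roots.

The following facts are standard \cite{J1}, \cite{Pr}.
\begin{itemize}
\item There is a nondegenerate invariant symmetric form $(\ ,\ )$ on $\g$,
defined over $\mathbb F_p$. Orbit maps for conjugation on $G$ and on $\g$ are
separable. The nilpotent cone is $G$-isomorphic to the unipotent variety.
\item A nilpotent element $e$ has an associated cocharacter $\gamma$, with
grading $\g=\bigoplus\g_i$ and parabolic subgroup $P_\gamma$. We have
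$e\in\g_2$ and $Z_G(e)\subset P_\gamma$, and $P_\gamma e$ is dense in
$\g_{\ge2}$. The dominant cocharacters that occur are the same as over $\CC$.
This matches each nilpotent orbit $\OO$ with a complex orbit $\OO_\CC$, which
has the same partition in the classical types.
\item There are finitely many nilpotent orbits, each with its Kirillov
symplectic form. Hence $k[\OO]$ is the normalization of $k[\overline\OO]$.
\end{itemize}
For a cone $X$ in $\g$, let $h(X)$ be the Hilbert series of $k[X]$. We compare
series coefficientwise. Then $h(\overline\OO)\le h(\OO)$, with equality exactly
when $\overline\OO$ is normal.

The Cartier operator $\cC$ acts on closed forms on smooth varieties
\cite[\S1.3]{BK}. It is additive, commutes with pullback, satisfies
$\cC(f^p\eta)=f\,\cC(\eta)$, and fixes products of forms $\dlog f$. Suppose that
$X=\Spec A$ is a normal variety and that $v$ is a nowhere vanishing top form on
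a smooth open subset whose complement has codimension at least two. Then
$\tau(f)=\cC(fv)/v$ generates $\Hom_A(\Fr_*A,A)$ over $\Fr_*A$. So $X$ is
Frobenius split when $1\in\tau(A)$, and strongly $F$-regular when for each
$c\ne0$ we have $1\in\tau^j(cA)$ for some $j\geq 1$. For affine varieties both
properties are local, ascend along smooth morphisms, and descend along smooth
surjections. Strong $F$-regularity implies the Cohen--Macaulay property. See
\cite{HH}, \cite{Ha}.

In the next two lemmas $A=\bigoplus_{n\ge0}A_n$ is a finitely generated normal
graded domain of positive dimension, with $A_0=k$ and $\m=A_{>0}$. The first is
a version of the criterion of Fedder and Watanabe \cite{FW}.

\begin{lem}\label{graded}
Suppose that $A$ has a form $v$ as above, homogeneous of degree $w>0$. If $A$
is Frobenius split, and is strongly $F$-regular away from $\m$, then $A$ is
strongly $F$-regular.
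\end{lem}

\begin{proof}
The map $\tau$ takes degree $n$ to degree $(n+w)/p-w$. So $\tau(f)=1$ for some
$f$ of degree $(p-1)w>0$. Let $c\neq0$. The ideals $\tau^j(cA)$ increase with
$j$, since $\tau(fa^p)=a$. Their union $J$ is stable under $\tau$, and by
hypothesis it contains a power of $\m$. Hence $f_j=f^{1+p+\dots+p^{j-1}}$ lies
in $J$ for large $j$, and $1=\tau^j(f_j)\in J$.
\end{proof}

The second is the weight argument of Teleman \cite{Te}.

\begin{lem}\label{weights}
Let $Y$ be a smooth variety and $Y\to\Spec A$ a projective, birational,
$\Gm$-equivariant morphism. Let $E$ be the fiber over $\m$. Then
$H^*(Y,\cO)$ lives in degrees $\ge0$ and $H^*_E(Y,\cO)$ lives in degrees $<0$.
\end{lem}

\begin{proof}
For each component $Y_j$ of the fixed locus, let $Y_j^+$ and $Y_j^-$ be the
sets of points with limit in $Y_j$ as $t\to0$ and as $t\to\infty$. They are
smooth and are affine over $Y_j$. The $Y_j^+$ partition $Y$, the $Y_j^-$
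partition $E$, and each partition comes from a filtration by closed subsets
\cite{BB}. It is therefore enough to bound the degrees in the local cohomology
along each stratum.

Let $N$ be the normal bundle of a stratum. The only nonzero local cohomology
sheaf has an exhaustive filtration with quotients $(S^nN^*)^*\otimes\det N$.
For $Y_j^+$, the bundle $N^*|_{Y_j}$ has negative degrees, and functions along
the fibers of $Y_j^+\to Y_j$ have degrees $\ge0$. By the graded Nakayama lemma,
the direct images of the quotients on $Y_j$ have degrees $\ge0$. For $Y_j^-$
all signs are reversed. In that case $N\ne0$, so the factor $\det N$ makes the
inequality strict.
\end{proof}

Now let $K$ be a finitely generated field over $k$. For $g,g'\in G(K)$ put
$$[g|g']=(g^{-1}dg\wedge dg'\,g'^{-1})\in\Omega^2_{K/k},$$
where the $\g$-valued one-forms are paired by $(\ ,\ )$. Invariance of the form
gives the cocycle identity $[g|g']+[gg'|g'']=[g|g'g'']+[g'|g'']$. Symmetry
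gives $[g|g^{-1}]=0$. Let $\Lambda\subset\Omega^2_{K/k}$ be the additive group
generated by the forms $\dlog a\wedge\dlog b$. The next lemma is a differential
form of the central extension of $G$ by $K_2$; compare \cite{BD}.

\begin{lem}\label{symbol}
There is a map $\beta:G(K)\to\Omega^2_{K/k}/\Lambda$ that vanishes on $U(K)$,
$U^-(K)$, $T(K)$ and $G(k)$, and satisfies
$$\beta(gg')=\beta(g)+\beta(g')+[g|g'].$$
\end{lem}

\begin{proof}
The cocycle makes $G(K)\times\Omega^2_{K/k}/\Lambda$ into a central extension
of $G(K)$. By \cite[\S6]{St}, the group $G(K)$ is presented by the generators
$x_\alpha(a)$ and three families of relations: additivity in $a$, the
commutator formula for non-opposite roots, and
$h_\alpha(a)h_\alpha(b)=h_\alpha(ab)$. Here $h_\alpha(a)$ is a word in
$x_{\pm\alpha}(\pm a^{\pm1})$ and constant root elements. We check these
relations for the lifts $(x_\alpha(a),0)$.

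Each relation of the first two families lies in a Weyl conjugate of $U(K)$.
The cocycle vanishes there because $\uni$ is isotropic. The word for
$h_\alpha(a)$ lifts to $(h_\alpha(a),0)$, since all its cocycle terms come from
$\Omega^2_{k(a)/k}=0$. Finally $[t|t']\in\Lambda$ for $t,t'\in T(K)$, because
the form takes values in $\mathbb F_p$ on coroots. This gives the third family.

We obtain a homomorphism $g\mapsto(g,\beta(g))$. Each of the four subgroups in
the statement is generated by elements $x_\alpha(a)$ or $h_\alpha(a)$, and the
cocycle vanishes on it modulo $\Lambda$. So $\beta$ vanishes on it.
\end{proof}

\section{A theorem for unipotent classes}

Let $\rho$ be half the sum of the positive roots. Let $\Delta\in k[G]$ be the
matrix coefficient with $\Delta(utu')=\rho(t)$ for $u\in U^-$, $t\in T$,
$u'\in U$. Kumar, Lauritzen and Thomsen used the Steinberg module, of which
$\Delta^{p-1}$ is a matrix coefficient, to split cotangent bundles of flag
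varieties \cite{KLT}. We show that this function splits every unipotent class.

The two-form in the proof is familiar over $\CC$ from Poisson geometry
\cite{EL}, where its Pfaffian is known \cite{ABM}. Logarithmic two-forms of
this kind appear in \cite{FG}.

\begin{thm}\label{split}
Every unipotent class $C$ of $G$ has an invariant nowhere vanishing top form
$v$ such that $\cC(\Delta^{p-1}v)=v$.
\end{thm}

\begin{proof}
Let $\dim C=2d$. Since $C$ is isomorphic to a nilpotent orbit, it has an
invariant nowhere vanishing top form $v$, unique up to a scalar.

\step1 We construct a logarithmic two-form on $C^\circ=C\cap U^-B$. This open
set is nonempty because $C$ meets $U$.

Identify $T_gC$ with $\g/\g^g$ by $\xi\mapsto\xi g-g\xi$. The formula
$$\kappa(\xi,\eta)=(\xi,(1-\Ad g)\eta)$$
defines an invariant nondegenerate bilinear form on the tangent bundle of $C$.
Put $\sigma_C(\xi,\eta)=\kappa(\eta,\xi)-\kappa(\xi,\eta)$. Write a point of
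$C^\circ$ as $g=ub$ with $u\in U^-$ and $b\in B$, and set
$$\sigma=[u|b]+\sigma_C .$$

Fix $g_0\in C$. Let $K=k(G)$, let $x\in G(K)$ be the generic point, and pull
back along $g=xg_0x^{-1}$. The form $\sigma_C$ becomes
$(\Ad(g_0^{-1})x^{-1}dx\wedge x^{-1}dx)=-[xg_0|x^{-1}]$. We compute $\beta(g)$
in two ways. As $\mathfrak t\perp\uni$, we have $\beta(b)=0$, and so
$\beta(g)=[u|b]$. As $\beta(xg_0)=\beta(x)$ and $\beta(x)+\beta(x^{-1})=0$, we
also have $\beta(g)=[xg_0|x^{-1}]$. Hence the pullback of $\sigma$ lies in
$\Lambda$. Write it as $\sum_i\sigma_i$ with
$\sigma_i=\dlog a_i\wedge\dlog b_i$.

Let $\sigma^{[d]}$ be the $d$-th divided power of $\sigma$, that is, its
Pfaffian. It pulls back to
$\sum_{i_1<\dots<i_d}\sigma_{i_1}\wedge\dots\wedge\sigma_{i_d}$, which is fixed
by $\cC$. The orbit map is separable, so pullback of forms is injective.
Therefore
\begin{equation}\label{fixed}
\cC(\sigma^{[d]})=\sigma^{[d]}.
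\end{equation}

\step2 We compute $\sigma^{[d]}$. Put $\phi=\Ad u^{-1}$ and $\psi=\Ad b$. Both
are isometries, and $\phi^{-1}\psi=\Ad g$. Let $J$ act by $1,0,-1$ on
$\uni,\mathfrak t,\uni^-$. The form $u^{-1}du+db\,b^{-1}=u^{-1}dg\,b^{-1}$
takes the value $(\phi-\psi)\xi$ on $\xi$. Its two summands are its components
in $\uni^-$ and $\mathfrak b$. Hence
\begin{align*}
[u|b](\xi,\eta)&=-\bigl(J(\phi-\psi)\xi,(\phi-\psi)\eta\bigr),\\
\sigma_C(\xi,\eta)&=(\phi\xi,\psi\eta)-(\psi\xi,\phi\eta)
=-\bigl((\phi+\psi)\xi,(\phi-\psi)\eta\bigr).
\end{align*}
Adding these gives $\sigma(\xi,\eta)=-2\kappa(\Phi\xi,\eta)$, where
$$\Phi=\phi^{-1}\Psi,\qquad \Psi=\tfrac12\bigl((1+J)\phi+(1-J)\psi\bigr).$$

The map $\Psi$ is the identity on $\mathfrak t$. On $\g/\mathfrak t$ it is the
direct sum of the map induced by $\phi$ on $\g/\mathfrak b^-$ and the map
induced by $\psi$ on $\g/\mathfrak b$. The first is unipotent and the second
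has determinant $\Delta(g)^{-2}$. Also $\Phi$ is the identity on $\g^g$, where
$\phi=\psi$. So $\Phi$ acts on $\g/\g^g$ with determinant $\Delta(g)^{-2}$.

Now $\det\kappa$ is invariant, so it is a nonzero constant times $v^2$. Thus
$(\sigma^{[d]})^2=\det\sigma$ is a nonzero constant times $(v/\Delta)^2$. After
rescaling $v$ we have $\sigma^{[d]}=v/\Delta$. Multiplying \eqref{fixed} by
$\Delta$ gives $\cC(\Delta^{p-1}v)=v$ on $C^\circ$, and hence on $C$.
\end{proof}

\section{A theorem for normalizations}

Let $\OO=Ge$ be a nilpotent orbit. Let $\widetilde\OO=G/H$ be a cover of it,
with $Z_G(e)^\circ\subset H\subset Z_G(e)$, and put
$X=\Spec k[\widetilde\OO]$. Then $X$ is normal and finite over $\overline\OO$,
and the complement of $\widetilde\OO$ has codimension at least two. In the next
theorem $\Gm$ acts on $\g$ by $t\cdot x=t^2x$. This action lifts to $X$ by
$t\cdot gH=g\gamma(t)H$. The Kirillov form has degree $2$, so the invariant top
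form $v$ has degree $\dim\OO$.

Over $\CC$, the normalization of $\overline\OO$ is Gorenstein with rational
singularities by Hinich \cite{Hi} and Panyushev \cite{Pa}. In characteristic
$p$, special families of orbits were treated in \cite{KLT}, \cite{Th} and
\cite{BP}.

\begin{thm}\label{regular}
\begin{enumerate}
\item[(a)] The $G$-module $k[X]$ has a good filtration.
\item[(b)] The variety $X$ is strongly $F$-regular and Gorenstein.
\item[(c)] If $Y$ is a smooth variety and $\pi:Y\to X$ is projective,
birational and $G\times\Gm$-equivariant, then
$R^i\pi_*\cO_Y=R^i\pi_*\omega_Y=0$ for $i>0$.
\end{enumerate}
\end{thm}

\begin{proof}
\step1 Transport Theorem \ref{split} to $\OO$ and pull it back to
$\widetilde\OO$. This shows that $f\mapsto\tau(\Delta^{p-1}f)$ is a Frobenius
splitting of $X$. The map $\tau$ is $G$-invariant. The function $\Delta^{p-1}$
is the image of a lowest weight vector tensored with a highest weight vector
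under a $G$-map $\mathrm{St}\otimes\mathrm{St}\to k[X]$, where $\mathrm{St}$ is
the Steinberg module. So the splitting is $B$-canonical
\cite[Lemma 4.1.6]{BK}. By Mathieu's theorem \cite[Theorem 4.2.13]{BK}, the
functions on a $G$-variety with such a splitting have a good filtration. This
proves (a).

\step2 We set up transverse slices. Let $\OO'=Ge'$ lie in
$\overline\OO\setminus\OO$. Grade $\g$ by a cocharacter $\gamma'$ associated to
$e'$. Since $\g^{e'}\subset\g_{\ge0}$, the space $[\g,e']=(\g^{e'})^\perp$
contains $\g_{>0}$. So it has a graded complement
$\mathfrak v\subset\g_{\le0}$. The action $t*x=\gamma'(t)^{-1}(t\cdot x)$
contracts $\Sigma=e'+\mathfrak v$ to $e'$. The map $G\times\Sigma\to\g$ is
smooth at $(1,e')$, and hence everywhere. Every orbit through a point of
$\Sigma\setminus\{e'\}$ has $e'$ in its closure and is different from $\OO'$.

Let $S=X\times_\g\Sigma$. The map $G\times S\to X$ is smooth, and its image
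contains the preimage of $\OO'$. Hence $S$ is normal and Frobenius split, of
dimension $w=\dim\OO-\dim\OO'>0$. Each component of $S$ is finite over
$\Sigma$. So it has the form $\Spec A$, with $A$ graded by $*$ as in Lemma
\ref{graded}, and $\m$ is its only point above $e'$.

The slice $\Sigma$ is cut out by $\dim\OO'$ affine linear functions $f_j$,
homogeneous for $*$. Their differentials form a basis of $T^*_{e'}\OO'$. The
invariant top form of $\OO'$ has degree $\dim\OO'$, so
$\sum\deg f_j=\dim\OO'$. The $f_j$ cut out $S\cap\widetilde\OO$ transversally
in $\widetilde\OO$. Therefore $v/\bigwedge_j df_j$ is a nowhere vanishing top
form on $S\cap\widetilde\OO$, of degree $w$. The complement of this open set in
$S$ has codimension at least two.

\step3 We show that $X$ is strongly $F$-regular above each orbit $\OO'$, by
descending induction on $\dim\OO'$. This is clear for $\OO'=\OO$. Otherwise the
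induction hypothesis shows that each $A$ in Step 2 is strongly $F$-regular away
from $\m$. By Lemma \ref{graded}, $S$ is strongly $F$-regular. So is
$G\times S$, and so is its image in $X$. Thus $X$ is Cohen--Macaulay. Since $v$
trivializes $\omega_X$, it is Gorenstein. This proves (b).

\step4 We prove that $R^i\pi_*\cO_Y=0$ by the same induction. The map $\pi$ is
an isomorphism over $\widetilde\OO$. For a smaller orbit, flat base change
along $G\times S\to X$ reduces us to showing that $H^i(Y_A,\cO)=0$ for $i>0$,
where $Y_A=Y\times_X\Spec A$. This variety is smooth, because
$G\times Y_A\to Y$ is smooth. Let $E$ be its fiber over $\m$. By induction,
$$H^i(Y_A\setminus E,\cO)=H^i(\Spec A\setminus\{\m\},\cO)=H^{i+1}_\m(A).$$
This group is zero unless $i+1=w$. In that case it is the graded dual of
$\omega_A\cong A(-w)$, so it lives in negative degrees. In the exact sequence
$$H^i_E(Y_A,\cO)\to H^i(Y_A,\cO)\to H^i(Y_A\setminus E,\cO),$$
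Lemma \ref{weights} now shows that the outer terms live in degrees $<0$ and the
middle term in degrees $\ge0$. So the middle term is zero. Finally,
Grothendieck duality gives $R\pi_*\omega_Y=\omega_X$, since $X$ is
Cohen--Macaulay.
\end{proof}

\begin{cor}\label{character}
The rings $k[\OO]$ and $\CC[\OO_\CC]$ have the same graded character. If
$\overline{\OO_\CC}$ is not normal, then $\overline\OO$ is not normal.
\end{cor}

\begin{proof}
Apply Theorem \ref{regular}(c) to the resolution
$G\times^{P_\gamma}\g_{\ge2}\to\Spec k[\OO]$. The character of $k[\OO]_n$ is
then the Euler characteristic of $S^n\g_{\ge2}^*$ on $G/P_\gamma$. This does
not depend on the field, and over $\CC$ it is the character of
$\CC[\OO_\CC]_n$ \cite{Mc}.

Next, $k[\overline\OO]_n$ is the image of $k[\g]_n\to k[G\times\g_{\ge2}]$.
This map is defined over $\mathbb Z$, and its rank can only drop modulo $p$. So
if $\overline{\OO_\CC}$ is not normal, then
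$h(\overline\OO)\le h(\overline{\OO_\CC})\lneq h(\OO_\CC)=h(\OO)$.
\end{proof}

In particular, this confirms the expectation of \cite[\S8]{ATW} that six rigid
orbits with non-normal closure over $\CC$ keep this property in good
characteristic.

The next statement is Broer's theorem \cite{Br} when the field is $\CC$. In
good characteristic it was proved in \cite{KLT} for $P=B$, and for general $P$
when the line bundle is ample. See \cite{Th} for further cases.

\begin{cor}\label{vanishing}
Let $P$ be a parabolic subgroup and $\cL$ a globally generated line bundle on
$G/P$. Then $H^i(T^*(G/P),\cL)=0$ for $i>0$.
\end{cor}

\begin{proof}
Let $Y=T^*(G/P)=G\times^P\uni_P$ and let $e\in\uni_P$ be a Richardson element.
Then $Z_G(e)^\circ\subset P$, and the dense orbit of $Y$ is the cover
$\widetilde\OO=G/Z_P(e)$. So there is a projective birational map $Y\to X$. The
symplectic volume form of $Y$ is invariant, hence a multiple of $v$. Thus
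$\tau$ preserves $\cO_Y$, and $Y$ is Frobenius split.

Let $D\subset Y$ be the pullback of an effective ample divisor on $G/P$. Choose
$0\ne c\in k[X]$ whose divisor on $Y$ contains $D$. By Theorem
\ref{regular}(b), $\tau^j(c'c)=1$ for some $j$ and some $c'\in k[X]$. Therefore
$\cO_Y\to\Fr^j_*\cO_Y(D)$ splits, and $H^i(Y,\cL)$ embeds in
$H^i(Y,\cL^{p^j}(D))$. The bundle $\cL^{p^j}(D)$ is ample. Ample bundles have
no higher cohomology on a split variety that is projective over an affine
variety \cite[Theorem 1.2.8]{BK}.
\end{proof}

\section{A theorem for $O(V)$ and $Sp(V)$}

In this section $k$ has any characteristic other than two, possibly zero. Let
$V$ carry a nondegenerate symmetric or alternating form. Write $I(V)$ for its
full isometry group and $\g(V)$ for the Lie algebra. Let $C_\lambda$ be the
nilpotent $I(V)$-orbit with partition $\lambda$. Its closure $Y_\lambda$ is the
union of the $C_\mu$ with $\mu\le\lambda$.

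Call a module for a product of isometry groups \emph{good} if it has a good
filtration for the identity component. Call a surjection good if its source,
target and kernel are good. We use the following facts.
\begin{itemize}
\item Extensions, direct summands and tensor products of good modules are good,
and so is the quotient of a good module by a good submodule. Taking invariants
under some of the factors preserves good modules and good surjections
\cite[II.4]{J2}. The component groups cause no trouble, since their orders are
powers of two.
\item Good filtrations restrict from $GL(V)$ to $SO(V)$ and $Sp(V)$ \cite{vdK}.
In particular $k[\Hom(V,V')]$ and $k[\g(V)]$ are good.
\item Suppose that the forms on $V$ and $V'$ have opposite symmetry. Then
$y\mapsto y^*y$ induces a good surjection
$k[\g(V)]\to k[\Hom(V,V')]^{I(V')}$. This is the first fundamental theorem,
together with the standard filtration of the symmetric determinantal and
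Pfaffian ideals \cite{DP}, \cite{Bo}.
\end{itemize}

\begin{thm}\label{hilbert}
The series $h(Y_\lambda)$ does not depend on the characteristic.
\end{thm}

The first two steps of the proof combine the construction of \cite[\S5]{KP}
with the method of Donkin \cite{Do}, as Goldstein did in \cite{Go}. We give
them in full.

\begin{proof}
\step1 Take $x\in C_\lambda$ and put $V_i=x^iV$, with the nondegenerate form
$\langle x^iu,x^iu'\rangle_i=\langle u,x^iu'\rangle$. The symmetry of these
forms alternates with $i$. Let $V_s$ be the last nonzero space, and put
$$W_i=\Hom(V_{i-1},V_i),\qquad M=\prod_{i=1}^sW_i,\qquad
R=\prod_{i=1}^sI(V_i).$$
Let $Z\subset M$ be the subscheme given by the $\dim R$ quadratic equations
$$y_iy_i^*=y_{i+1}^*y_{i+1}\quad\text{in }\g(V_i)\qquad
(1\le i\le s,\ \ y_{s+1}=0).$$
We show that $Z$ is a reduced complete intersection.

Put $\Theta(y)=y_1^*y_1$. Then $\Theta(y)^i=y_1^*\cdots y_i^*y_i\cdots y_1$ has
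rank at most $\dim V_i$. So $\Theta(Z)\subset Y_\lambda$, and all the $y_i$ are
surjective when $\Theta(y)\in C_\lambda$. Taking each $y_i$ to be $x$ shows
that $C_\lambda\subset\Theta(Z)$.

The group $I(V_{i-1})\times I(V_i)$ has finitely many orbits on the set of
$y\in W_i$ with $y^*y$ nilpotent, and their orbit maps are separable. Indeed,
the corresponding statements hold for nilpotent representations of the cyclic
quiver with two vertices. Richardson's tangent space argument carries them to
the fixed points of an involution, since $2\ne0$. Let $O_i$ be one of these
orbits, and suppose that $y\mapsto(y^*y,yy^*)$ takes it onto
$C_{i-1}\times C_i$. Up to scalars, this map is the moment map of the
symplectic space $W_i$. So the symplectic form has rank at most
$\dim C_{i-1}+\dim C_i$ on $O_i$, and
$$2\dim O_i\le\dim W_i+\dim C_{i-1}+\dim C_i .$$

The set $Z$ is a finite union of fiber products of such orbits $O_1,\dots,O_s$
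over $C_1,\dots,C_{s-1}$, with $C_s=0$. Each has dimension
$$\sum_{i\ge1}(\dim O_i-\dim C_i)\le\tfrac12(\dim M+\dim C_0).$$
The usual formula for the dimension of an orbit gives
$\dim C_\lambda=\dim M-2\dim R$. Hence $Z$ is a complete intersection, and
$\Theta^{-1}(C_\lambda)$ is dense in it. On that subset the maps
$z\mapsto zy_i^*+y_iz^*$ are onto $\g(V_i)$, so the equations have independent
differentials. Thus $Z$ is reduced.

\step2 Let $Z_i$ and $R_i$ be built in the same way from $V_i,\dots,V_s$, so
that $Z_0=Z$ and $Z_s$ is a point. We prove by descending induction on $i$ that
$k[Z_i]$ is good for $I(V_i)\times R_i$, and that
$k[\g(V_i)]\to k[Z_i]^{R_i}$ is a good surjection. The case $i=s$ is clear.

By Step 1, the ideal $J$ of $Z_{i-1}$ in the good module $k[W_i]\otimes k[Z_i]$
is generated by a regular sequence spanning a copy of $\g(V_i)^*$. So $J_n$ is
filtered by the modules $S^j\g(V_i)^*\otimes k[Z_{i-1}]_{n-2j}$ with $j\ge1$.
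Induction on $n$ shows that $J$ and $k[Z_{i-1}]$ are good. Taking
$R_i$-invariants, we obtain good surjections
$$k[W_i]\otimes k[\g(V_i)]\to k[W_i]\otimes k[Z_i]^{R_i}\to k[Z_{i-1}]^{R_i}.$$

The composite factors through restriction to the graph of $y\mapsto yy^*$. This
restriction is an equivariantly split surjection onto $k[W_i]$. So
$k[W_i]\to k[Z_{i-1}]^{R_i}$ is onto, and its kernel is a direct summand of a
good module. Take $I(V_i)$-invariants and compose with
$k[\g(V_{i-1})]\to k[W_i]^{I(V_i)}$. This completes the induction. As $Z$ is
reduced, we conclude that $k[Y_\lambda]=k[Z]^R$.

\step3 With split forms, $Z$, $R$ and $\Theta$ are defined over
$\mathbb Z[1/2]$. Each graded piece of the coordinate ring of $Z$ is free over
this ring, because all the fibers are complete intersections of the same
degrees. The space $k[Y_\lambda]_n$ is the image of $k[\g(V)]_n\to k[Z]_{2n}$,
so its dimension is at most the complex one. It is also the space of invariants
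in $k[Z]_{2n}$, so its dimension is at least the complex one.
\end{proof}

\section{Main theorem}

From now on $G$ is of type $B$, $C$ or $D$, the characteristic $p$ is odd, and
$\g=\g(V)$. We first recall the answer over $\CC$ \cite[\S\S16--17]{KP},
\cite{So}. Call two distinct parts of $\lambda$ \emph{adjacent} if no part lies
strictly between them. In types $B$ and $D$, count $0$ as a part. A complex
orbit with partition $\lambda$ has normal closure exactly in these cases:
\begin{enumerate}
\item[(i)] the type is $C$, and no two adjacent parts are both odd;
\item[(ii)] the type is $B$ or $D$, and no two adjacent parts are both even;
\item[(iii)] $\lambda$ is very even, of the form $(a^{2r})$ or $(a^{2r},b^2)$
with $a>b$.
\end{enumerate}
We also use that every $Y_\lambda$ is seminormal over $\CC$ \cite[\S16]{KP}.

\begin{lem}\label{notveryeven}
In cases {\rm(i)} and {\rm(ii)}, the closure of $\OO$ is normal.
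\end{lem}

\begin{proof}
Here $\lambda$ is not very even, so $\overline\OO=Y_\lambda$. Theorem
\ref{hilbert} and Corollary \ref{character} give
$h(\overline\OO)=h(\overline{\OO_\CC})=h(\OO_\CC)=h(\OO)$.
\end{proof}

\begin{lem}\label{rectangle}
The two very even orbits with partition $\lambda=(a^{2r})$ have normal closure.
\end{lem}

\begin{proof}
Let $Y_\pm$ be the two closures, which are exchanged by $O(V)$. The unique
largest orthogonal partition below $\lambda$ is
$\mu=(a^{2r-2},(a-1)^2,1^2)$. So the scheme $Y_+\cap Y_-$ has underlying set
$Y_\mu$. For either orbit $\OO$ we get
\begin{equation}\label{mv}
2h(\overline\OO)=h(Y_\lambda)+h(Y_+\cap Y_-)\ge h(Y_\lambda)+h(Y_\mu).
\end{equation}
Over $\CC$ the intersection is reduced. Indeed, if $f\in\CC[Y_+]$ vanishes on
$Y_\mu$, then its extension by zero is regular on $Y_\lambda$, by
seminormality. Since the complex $Y_\pm$ are normal, it follows that
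$h(Y_\lambda)+h(Y_\mu)=2h(\OO)$ over $\CC$. By Theorem \ref{hilbert} and
Corollary \ref{character}, this identity also holds over $k$. Now \eqref{mv}
gives $h(\overline\OO)\ge h(\OO)$.
\end{proof}

For $(a^{2r},b^2)$ we follow the plan of Sommers \cite{So}, who compares the
orbit with $(a^{2r},b+1,b-1)$. His two shifting theorems must be replaced by a
statement valid in characteristic $p$.

Let $V$ be orthogonal of dimension $2l$, and let $\mathbf c=(c_1,\dots,c_m)$ be
a composition of $l$. Consider the isotropic flags
$0=F_0\subset F_1\subset\dots\subset F_m$ with $\dim F_i/F_{i-1}=c_i$, where
$F_m$ lies in one of the two families $\pm$ of maximal isotropic subspaces. The
cotangent bundle of this flag variety is
$$\cT^\pm_{\mathbf c}=\{(F_\bullet,x): x\in\g,\ xF_i\subset F_{i-1}
\text{ for all }i\}.$$
On it we have the line bundles
$\cL(n_1,\dots,n_m)=\bigotimes_i\det(F_i/F_{i-1})^{-n_i}$.

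\begin{lem}\label{flop}
The groups $H^j(\cT^\pm_{\mathbf c},\cL(n_1,\dots,n_m))$ are unchanged by each
of the following moves.
\begin{enumerate}
\item[(a)] If $|c_i-c_{i+1}|=1$ and $n_i-n_{i+1}=-1$, exchange $c_i$ with
$c_{i+1}$ and $n_i$ with $n_{i+1}$.
\item[(b)] If $c_m\ge3$ is odd and $n_m=-1$, change the family and replace
$n_m$ by $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\cT,\cL)$ and $(\cT',\cL')$ be the data before and after the move. In (a)
put $W=F_{i+1}/F_{i-1}$, of dimension $2s+1$. In (b) put $i=m$ and
$W=F_{m-1}^\perp/F_{m-1}$, of dimension $2(2s+1)$. Forgetting $F_i$ maps $\cT$
and $\cT'$ properly to a common variety $\mathcal B$, consisting of pairs of a
shorter flag and an element of $\g$ preserving it. Locally on the shorter flag
variety, each map is the product of a smooth variety with the moment map of
$T^*\mathrm{Gr}$, followed by a closed embedding. Here $\mathrm{Gr}$ is a
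Grassmannian of $W$, which in (b) consists of maximal isotropic subspaces. It
suffices to show that $\cL$ and $\cL'$ have the same direct image on
$\mathcal B$ and no higher direct images.

Consider the open sets where $x|_W$ has its largest rank, which is $s$ in (a)
and $2s$ in (b). Their complements have codimension at least two. Let $F$ and
$F'$ be the subspaces of $W$ given by $F_i$ in $\cT$ and $\cT'$. In (a) they
are the image and the kernel of $x|_W$, in some order, and $x$ identifies
$W/\ker$ with the image. In (b) they are the two maximal isotropic subspaces
containing the image $I$. There $x$ defines a symplectic form on $I$, and $F/I$
is dual to $F'/I$, so that $\det F\cong(\det F')^{-1}$. In both cases the two
open sets are identified over $\mathcal B$, and $\cL$ corresponds to $\cL'$.
Since $\cT$ and $\cT'$ are smooth, the direct images agree.

It remains to prove that $H^j(T^*\mathrm{Gr},(\det F^*)^{\pm1})=0$ for $j>0$.
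We filter the functions along the fibers by Schur functors and pass to line
bundles on the full flag variety of $W$.

In (a) we may assume by duality that $\dim F=s$. The Cauchy filtration of
$S(F^*\otimes W/F)$ leads to the weights
$$(\nu_1\pm1,\dots,\nu_s\pm1,0,-\nu_s,\dots,-\nu_1),\qquad
\nu_1\ge\dots\ge\nu_s\ge0.$$
Such a weight is either dominant or has pairing $-1$ with a simple coroot. In
the first case Kempf's theorem applies. In the second all cohomology vanishes.

In (b) the filtration of $S(\wedge^2F^*)$ from \cite{Bo} leads to the weights
$$(\nu_1,\nu_1,\dots,\nu_s,\nu_s,0)\pm(1,\dots,1),\qquad
\nu_1\ge\dots\ge\nu_s\ge0.$$
Such a weight is dominant for $D_{2s+1}$ unless the sign is negative and
$\nu_s\le1$. In that case its pairings with the adjacent simple coroots
$\epsilon_{2s-1}-\epsilon_{2s}$ and $\epsilon_{2s}+\epsilon_{2s+1}$ are $0$ and
$\nu_s-2$. The line bundle then comes from a $\mathbb P^2$-bundle, on whose
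fibers it is $\cO(-1)$ or $\cO(-2)$. So all its cohomology vanishes.
\end{proof}

\begin{lem}\label{sommers}
The two very even orbits with partition $(a^{2r},b^2)$, where $a>b$, have
normal closure.
\end{lem}

\begin{proof}
Let $\mathbf d$ be a sequence with $\frac{a-b}2-1$ entries equal to $2r$ and
$\frac b2-1$ entries equal to $2r+2$. We use the description of Richardson
orbits in \cite{He}, which is valid for $p\ne2$. The two varieties
$\cT^\pm_{(2r,2r+2,\mathbf d)}$ map onto the two closures in question. Choose a
sign and call the image $\overline\OO$. With the same sign, put
$\cT=\cT^\pm_{(2r+1,2r+1,\mathbf d)}$. It maps onto the closure of the orbit
$\OO'$ with partition $(a^{2r},b+1,b-1)$.

The centralizer in $SO(V)$ of an element of $\OO'$ is generated by its identity
component and $-1$. So $\cT\to\overline{\OO'}$ is birational. By Lemma
\ref{notveryeven}, $\overline{\OO'}$ is normal. Hence every regular function on
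$\cT$ comes from $k[\g]$.

Let $E\subset\cT$ be the divisor of $\det(x:F_2/F_1\to F_1)$. It is a bundle
over the flag variety whose fiber is the product of an affine space and the
determinantal hypersurface. So $E$ is irreducible and normal. The image of $E$
in $\g$ is $\overline\OO$. Indeed, for an endomorphism of $F_2$ with square
zero and rank at most $2r$, there are subspaces of both dimensions $2r$ and
$2r+1$ between its image and its kernel.

We have $\cO(-E)=\cL(1,-1,0,\dots,0)$. Use move (a) of Lemma \ref{flop} to
carry the second block past each entry of $\mathbf d$. Then use move (b), and
carry the block back with move (a). The line bundle changes as follows:
$$\cL(1,-1,0,\dots,0)\to\cL(1,0,\dots,0,-1)\to\cL(1,0,\dots,0,1)
\to\cL(1,1,0,\dots,0).$$
The last bundle is $\det F_2^*$, which is globally generated. By Corollary
\ref{vanishing}, $H^1(\cT,\cO(-E))=0$. Therefore $k[\g]\to H^0(E,\cO_E)$ is
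onto.

Let $f\in k[\OO]$. It is integral over $k[\overline\OO]$, so its pullback to
the normal variety $E$ is regular. This pullback comes from a polynomial on
$\g$, and that polynomial agrees with $f$ on $\OO$. Hence
$k[\OO]=k[\overline\OO]$.
\end{proof}

\begin{thm}
Let $G$ be of type $B$, $C$ or $D$ over an algebraically closed field of odd
characteristic. A nilpotent orbit $\OO$ has normal closure if and only if
$\OO_\CC$ does, that is, if and only if its partition satisfies {\rm(i)},
{\rm(ii)} or {\rm(iii)}. In that case $\overline\OO$ is strongly $F$-regular
and Gorenstein with rational singularities, and $k[\overline\OO]$ has a good
filtration and the same graded character as over $\CC$.
\end{thm}

\begin{proof}
The condition is necessary by Corollary \ref{character}. It is sufficient by
Lemmas \ref{notveryeven}, \ref{rectangle} and \ref{sommers}. The remaining
assertions are Theorem \ref{regular} and Corollary \ref{character}.
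\end{proof}

Two questions are not settled here. For the exceptional groups, Corollary
\ref{character} gives only one direction of the comparison with $\CC$. We have
not shown that a normal closure stays normal in every good characteristic (for
$E_6$, see \cite{Ch}). We also make no claim about the bad prime $2$ in the
classical types.

\end{document}
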